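\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm_intro}{Theorem}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}

\title{Efficient triangulations of products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Bucher, the product of the closed orientable surfaces of genera $g,h\geq2$ has simplicial volume $24(g-1)(h-1)$. This is a lower bound for the number of $4$-simplices in any triangulation. We prove that it is asymptotically sharp: as $g,h\to\infty$, the product can be triangulated with $(24+o(1))gh$ simplices. Consequently the stable $\Delta$-complexity and the stable integral simplicial volume of every product of two closed hyperbolic surfaces equal its simplicial volume, in contrast with the case of hyperbolic $4$-manifolds. The triangulations are locally modelled on the Hilbert modular surface of $\Q(\sqrt5)$.
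\end{abstract}

\maketitle

\section*{Introduction}

There are three standard ways to count the simplices needed to build a closed oriented manifold $M$. The simplicial volume $\|M\|$ of Gromov~\cite{Gromov} is the infimum of the $\ell^1$-norms of real fundamental cycles. The integral simplicial volume $\|M\|^\Z$ is defined in the same way with integral cycles. The $\Delta$-complexity $\sigma(M)$ is the least number of top-dimensional simplices in a triangulation, that is, in a description of the PL manifold $M$ by simplices glued along their facets. The last two invariants become multiplicative under finite coverings after stabilization~\cite{MT,FFM}:
$$
\|M\|^\Z_\infty=\inf\frac{\|\widetilde M\|^\Z}{d}\,,\qquad
\sigma_\infty(M)=\inf\frac{\sigma(\widetilde M)}{d}\,,
$$
where $\widetilde M\to M$ ranges over the finite coverings and $d$ is the degree. Both are at least $\|M\|$.

Francaviglia, Frigerio and Martelli~\cite{FFM} ask for which manifolds $\sigma_\infty(M)=\|M\|$. In other words, when can almost minimal fundamental cycles be obtained from triangulations of coverings? This is the case for hyperbolic surfaces. Frigerio, Grammatica and Martelli~\cite{FGM} obtain in this way their non-equidistributed efficient cycles on manifolds commensurable with the Gieseking manifold. The equality $\|M\|^\Z_\infty=\|M\|$ holds for all closed aspherical $3$-manifolds~\cite{FLPS,FLMQ}. In higher dimensions the basic result is negative.

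\begin{thm_intro}[\cite{FFM}]
For every $n\geq4$ there is $C_n<1$ such that every closed oriented hyperbolic $n$-manifold satisfies $\|M\|\leq C_n\sigma_\infty(M)$ and $\|M\|\leq C_n\|M\|^\Z_\infty$.
\end{thm_intro}

The other geometry for which a positive simplicial volume has been computed is $\Hy^2\times\Hy^2$. Let $\Sigma_g$ be the closed oriented surface of genus $g$.

\begin{thm_intro}[\cite{Bucher}]\label{bucher}
For $g,h\geq2$ we have $\|\Sigma_g\times\Sigma_h\|=6\chi(\Sigma_g\times\Sigma_h)=24(g-1)(h-1)$.
\end{thm_intro}

The proof is cohomological and produces no cycles. Subdividing a product of two triangulations takes about $96gh$ simplices. Bowen, De Loera, Develin and Santos~\cite{BDDS} used products of polygons to build real cycles of norm about $52gh$, and showed that their method cannot go below $32gh$. Bucher asked whether a product of surfaces can be covered by ideal simplices as efficiently as a surface can. The problem of exhibiting almost minimal cycles on these products is singled out in the introduction of~\cite{FGM}. We show that such cycles can be obtained from triangulations.

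\begin{thm_intro}\label{main}
We have
$$
\lim_{g,h\to\infty}\frac{\sigma(\Sigma_g\times\Sigma_h)}{gh}=\lim_{g,h\to\infty}\frac{\|\Sigma_g\times\Sigma_h\|^\Z}{gh}=24\ .
$$
\end{thm_intro}

No relation between $g$ and $h$ is assumed. The question of~\cite{FFM} is thus settled for products of hyperbolic surfaces.

\begin{thm_intro}\label{stable}
Let $M$ be a closed oriented $4$-manifold finitely covered by a product of two hyperbolic surfaces. Then
$$
\sigma_\infty(M)=\|M\|^\Z_\infty=\|M\|=6\chi(M)\ .
$$
\end{thm_intro}

The proof has three ingredients.
\begin{enumerate}
\item The Hilbert modular surface of $\Q(\sqrt5)$ plays the role of the Gieseking manifold. Its congruence coverings $N$ have simple spines with exactly $6\chi(N)$ vertices. The underlying decomposition goes back to G\"otzky~\cite{Goetzky}, and $6\chi(N)$ is the simplicial volume of $N$ by~\cite{LS}.
\item We transfer this structure to a manifold assembled from products of polygons, using the action of a product of two free groups on the frame bundle of $N$. Transfers between lattices are also used in~\cite{FLPS}, where the relevant action is approximated by finite actions. We construct something weaker: two families of permutations of a finite set which commute at most points. The result is not a product, but a family of surfaces whose bands are occasionally detached and reattached elsewhere.
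\item After many reflections along the boundaries of its fibres, any such family embeds in a genuine product of closed surfaces. The complement does not depend on the number of reflections, so it becomes negligible.
\end{enumerate}
The argument gives no useful rate of convergence. It does not apply to irreducible cocompact lattices.

\subsection*{Plan of the paper}
Section~\ref{prelim} sets up a way of counting simplices by means of dual cell decompositions. Sections~\ref{hilbert}, \ref{random} and~\ref{reflection} provide the three ingredients and are independent of one another. They are combined in Section~\ref{products}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}
We write $X=\Hy^2\times\Hy^2$ and $G=G_1\times G_2$, where $G_i={\rm PSL}_2(\R)$. All the compact manifolds, cells and maps between them that we use are semialgebraic. This makes sense in quotients of $X$, since $G$ acts algebraically. A compact semialgebraic set has a triangulation in which finitely many given closed semialgebraic subsets are subcomplexes~\cite[Theorem 9.2.1]{BCR}. Semialgebraically homeomorphic compact polyhedra are PL homeomorphic~\cite{SY}. We may therefore use PL topology freely.

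\subsection{Ball complexes}
A \emph{ball complex} is a finite regular CW complex whose closed cells are PL balls. Cells are always closed, and the \emph{interior} of a ball is the complement of its boundary sphere.

Let $\cC$ be a ball complex on a compact $4$-manifold. A \emph{flag} at a vertex $v$ is a chain of cells $v=c_0\subset\dots\subset c_4$ with $\dim c_i=i$. A vertex is \emph{simple} if it is not in the boundary of the manifold and the cells containing it are ordered like the proper subsets of a set with five elements. The \emph{weight} of a vertex is $1$ if it is simple, and is its number of flags otherwise. We denote by $w(\cC)$ the total weight of all the vertices, and by $w_\partial(\cC)$ that of the boundary vertices.

\begin{lemma}\label{dual}
If $\cC$ is a ball complex on a closed oriented $4$-manifold $M$, then $\sigma(M)\leq w(\cC)$ and $\|M\|^\Z\leq w(\cC)$.
\end{lemma}
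\begin{proof}
The dual ball complex has one $4$-cell for each vertex $v$. This cell is combinatorially a simplex if $v$ is simple. In general, the $4$-simplices of its barycentric subdivision correspond to the flags at $v$. In order of increasing dimension, replace each dual cell which is not a simplex by the cone over its already subdivided boundary. Faces of simplices are never subdivided, so we obtain a triangulation with at most $w(\cC)$ simplices. They are all embedded, so ordering the vertices gives an integral fundamental cycle.
\end{proof}

\subsection{Merging cells}
We will build ball complexes of small weight by coarsening fine triangulations.

\begin{lemma}\label{merge}
Let $\cC$ be a ball complex on a compact $4$-manifold. Let $\cF$ be a family of balls, each a union of cells of $\cC$, such that:
\begin{enumerate}
\item their interiors are pairwise disjoint, and the union $O$ of the interiors is open;
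\item the interior of each member is contained in, or disjoint from, each other member.
\end{enumerate}
Then the members of $\cF$ and the cells of $\cC$ disjoint from $O$ form a ball complex. Each of its vertices has at most as many flags as it has in $\cC$.
\end{lemma}
\begin{proof}
The complement of $O$ is a subcomplex of $\cC$, and by (2) the boundary of each member is a union of cells of the new decomposition. Given a new flag $(c_i)$, put $d_0=c_0$ and let $d_{i+1}$ be the unique $(i+1)$-cell of $\cC$ in $c_{i+1}$ containing $d_i$. The flag $(d_i)$ determines $(c_i)$.
\end{proof}

We say that the members of $\cF$ have been \emph{merged}. Suppose that a coarser cell decomposition is given on a sufficiently large neighbourhood of a set $A$. Then the coarse cells meeting $A$ can be merged, because every coarse cell containing one of them also meets $A$.

\section{The Hilbert modular surface of $\Q(\sqrt5)$}\label{hilbert}

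Let $\varphi=(1+\sqrt5)/2$ and $\cO=\Z[\varphi]$, and denote Galois conjugation by $a\mapsto a'$. The ring $\cO$ is principal and its units are $\pm\varphi^n$. Since $2$ and $3$ are inert, every non-zero non-unit $a$ satisfies $|aa'|\geq4$.

The two real embeddings make ${\rm PSL}_2(\cO)$ a lattice in $G$. For $k\geq2$ let $\Lambda_k$ be its principal congruence subgroup of level $2^k$, which is torsion-free, and put $N_k=\Lambda_k\backslash X$.

A \emph{cusp} is a point $-d/c$ of $\mathbb P^1(\Q(\sqrt5))$, with $c,d\in\cO$ coprime. Its \emph{height} at $(z,z')=(x+iy,x'+iy')\in X$ is
$$
h_{-d/c}(z,z')=\frac{yy'}{|cz+d|^2\,|c'z'+d'|^2}\ .
$$
Let $h$ be the maximum of the heights of all the cusps. The group ${\rm PGL}_2(\cO)$ acts on $X$ by possibly orientation-reversing isometries, and it permutes the heights. We use the following standard facts~\cite[Chapters I and IV]{vdG}. On a compact set only finitely many heights exceed a given positive number. The subsets $\{h\leq t\}$ of $N_k$ are compact. Finally, $\vol(N_k)=4\pi^2\chi(N_k)$.

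\subsection{Cliques}
Two cusps $-d/c$ and $-d_1/c_1$ are \emph{adjacent} if $cd_1-c_1d$ is a unit. A \emph{clique} is a set of pairwise adjacent cusps. The group ${\rm PGL}_2(\cO)$ carries every clique with one, two or three elements to $\{\infty\}$, $\{\infty,0\}$ or $\{\infty,0,1\}$. Every set of cusps has two cyclic orders, one from each real embedding.

\begin{lemma}\label{cliques}
The cusps adjacent to $\infty$, $0$ and $1$ span a cycle of length six in the adjacency graph. In particular every maximal clique has five elements. No two elements of a maximal clique are consecutive in both of its cyclic orders.
\end{lemma}
\begin{proof}
If $u$ and $1-u$ are units, then the norm and trace of $u$ are $(1,3)$, $(-1,1)$ or $(-1,-1)$. This gives the six cusps
$$
\varphi^2,\quad\varphi,\quad\varphi^{-1},\quad\varphi^{-2},\quad-\varphi^{-1},\quad-\varphi\ .
$$
The stabilizer of $\{\infty,0,1\}$ permutes them transitively. Among them $\varphi$ is adjacent exactly to $\varphi^2$ and $\varphi^{-1}$, whose difference is $2$. So the graph is a hexagon, and every maximal clique is equivalent to $\{\infty,0,1,\varphi,\varphi^2\}$ or to $\{\infty,0,1,\varphi,\varphi^{-1}\}$. The cyclic orders are
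$$
(\infty,0,1,\varphi,\varphi^2),\quad(\infty,\varphi,0,\varphi^2,1)
$$
in the first case, and
$$
(\infty,0,\varphi^{-1},1,\varphi),\quad(\infty,\varphi^{-1},\varphi,0,1)
$$
in the second.
\end{proof}

\begin{lemma}\label{coordinates}
If $\{c_0,\dots,c_4\}$ is a clique, then the four functions $\log(h_{c_i}/h_{c_0})$, $i=1,\dots,4$, define an injective local diffeomorphism $X\to\R^4$.
\end{lemma}
\begin{proof}
Call a function on the circle \emph{unimodal} if it has one maximum and one minimum and is strictly monotone between them. Suppose that each of $f_1,f_2$ is constant or unimodal, and that $f_1(c_i)=f_2(c_i')$ for all $i$. We claim that both are constant.

Otherwise both are unimodal, and no value occurs more than twice among the five numbers $f_1(c_i)$. Some superlevel set of these numbers then has two or three elements. It is an interval for both cyclic orders, so either it or its complement contradicts Lemma~\ref{cliques}.

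Up to a constant factor, $h_c$ is the product of the Poisson kernels at $c$ and at $c'$. Hence, for $p,q\in X$,
$$
\log h_c(p)-\log h_c(q)=f_1(c)+f_2(c')\ ,
$$
where $f_j$ is unimodal if the $j$-th coordinates of $p$ and $q$ differ, and is zero otherwise. By the claim, this expression is constant on the clique only if $p=q$. The derivative of $\log h_c$ along a tangent vector has the same form, so the differential is injective too.
\end{proof}

\begin{lemma}\label{minkowski}
We have $h>1/4$ everywhere. The cusps realizing $h$ at a given point form a clique, and there is only one if $h>1$.
\end{lemma}
\begin{proof}
The vectors $(cz+d,c'z'+d')$ with $c,d\in\cO$ form a lattice of covolume $5yy'$ in $\mathbb C^2$. The convex body $|\omega|+|\omega'|\leq t$ has volume $\pi^2t^4/6$, and on it $|\omega\omega'|^2\leq t^4/16$. Minkowski's theorem gives a non-zero lattice vector with $|\omega\omega'|^2\leq30yy'/\pi^2$. Hence $h\geq\pi^2/30>1/4$.

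For two distinct cusps put $\delta=cd_1-c_1d$. The imaginary part of $(cz+d)\overline{(c_1z+d_1)}$ is $\delta y$, and similarly in the second factor. So the product of the two heights is at most $(\delta\delta')^{-2}$. This is at most $1$, and at most $1/16$ if the cusps are not adjacent.
\end{proof}

\subsection{A simple spine}
For a clique $\kappa$, let $X(\kappa)$ be the set where all the cusps of $\kappa$ realize $h$. By Lemmas~\ref{coordinates} and~\ref{minkowski}, it is a manifold with corners of dimension $5-|\kappa|$. Its boundary is the union of the sets $X(\kappa\cup\{c\})$. If $|\kappa|\geq2$ then $X(\kappa)\subset\{h\leq1\}$, so the stabilizer of $\kappa$ acts cocompactly on $X(\kappa)$. In particular $X(\kappa)$ is compact if $|\kappa|\geq3$.

Adjacent cusps are distinct modulo $2$. Therefore an element of $\Lambda_k$ which does not move $X(\kappa)$ off itself fixes every cusp of $\kappa$, and the quotient of $X(\kappa)$ by its stabilizer embeds in $N_k$. The union of these quotients for $|\kappa|\geq2$ is the \emph{spine} of $N_k$. Those with $|\kappa|=2$ are its \emph{walls}.

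\begin{prop}\label{spine}
For $|\kappa|=5,4,3$ the set $X(\kappa)$ is respectively a point, an arc and a hexagon. The walls are solid tori. The set $X(\infty)$ is a product $\partial X(\infty)\times[0,\infty)$ along the flow which multiplies $y$ and $y'$ by the same factor. The spine has $6\chi(N_k)$ vertices.
\end{prop}
\begin{proof}
Along the flow, $h_\infty/h_c$ increases strictly for every $c\neq\infty$. Moreover $X(\infty)$ contains $\{yy'\geq1\}$ and misses $\{yy'\leq1/4\}$. So every flow line meets $\partial X(\infty)$ exactly once. This gives the product structure, and by transitivity shows that $X(\infty,0)$ is non-empty.

The set $X(\infty,0)$ has codimension zero in the hypersurface $\{|zz'|=1\}$. Its stabilizer in $\Lambda_k$ is infinite cyclic, and the quotient of the hypersurface is $S^1\times\R^2$. The wall is compact, so it has boundary, and $X(\infty,0,1)$ is non-empty.

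The set $X(\infty,0,1)$ lies in the surface $\Pi=\{|zz'|=|(z-1)(z'-1)|=1\}$. We parametrize $\Pi$ by the pairs $(a,b)=(|z|,|z-1|)$ such that both $(1,a,b)$ and $(1,a^{-1},b^{-1})$ satisfy the strict triangle inequalities. These conditions are preserved by $(a,b)\mapsto(a^t,b^t)$ for $0\leq t\leq1$. Thus $\Pi$ is open and star-shaped in logarithmic coordinates, and is a plane.

Label each side of $X(\infty,0,1)$ by its fourth cusp $c$. The function $\log(h_c/h_\infty)$ has no critical point on $\Pi$ by Lemma~\ref{coordinates}, so it cannot vanish on a circle. Hence every boundary circle has corners. A corner corresponds to an edge of the hexagon of Lemma~\ref{cliques}, and each edge occurs at most once by the injectivity in Lemma~\ref{coordinates}. The two ends of a side labelled $c$ therefore correspond to the two edges at $c$. It follows that every boundary circle contains all six possible corners. So there is only one circle, and $X(\infty,0,1)$ is a hexagon. The statements for $|\kappa|=4,5$ follow.

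The boundary of $X(\infty,0)$ consists of the hexagons $X(\infty,0,u)$, where $u$ is a unit. It is connected, since $u$ is adjacent to $\pm\varphi u$ and the elements $\pm\varphi$ generate the units. The boundary of the wall is a closed orientable surface tiled by hexagons, three at each vertex, so it is a torus. This torus in $S^1\times\R^2$ is compressible, so it either bounds a solid torus or lies in a ball. The second case is excluded because its preimage in the universal covering is connected.

If the spine has $v$ vertices, then it has $5v/2$ edges and $10v/6$ hexagons. Attaching solid tori along their boundaries does not change the Euler characteristic, and $N_k$ deformation retracts onto the spine. Hence $\chi(N_k)=v(1-5/2+10/6)=v/6$.
\end{proof}

\subsection{Cutting the cusps into balls}
We now pass to coverings in which the cusps can be cut into balls cheaply, in the spirit of the characteristic coverings of~\cite{FFM,FGM}. We will also need the resulting complex to be standard near its boundary.

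Let $E$ be the quotient of $X$ by the stabilizer of $\infty$ in ${\rm PSL}_2(\cO)$, which consists of the maps $z\mapsto u^2z+a$. On $E$, height means $yy'$. The level sets are torus bundles over the circle, whose fibres have coordinates $x,x'$. Fix once and for all a triangulation $\tau$ of $\{yy'=1\}$. Let $\cE$ be the product ball complex $\tau\times[1,2]$ on $\{1\leq yy'\leq2\}$.

Moving each cusp to $\infty$ and dividing $z,z'$ by $2^k$ gives a finite locally isometric covering
$$
\pi_k\colon N_k\cap\{h>1\}\longrightarrow E\cap\{yy'>4^{-k}\}\ ,
$$
which divides heights by $4^k$. We use the same name for its composition with $N_l\to N_k$ for $l\geq k$. For $t\geq1$, the fraction of the volume of $N_l$ lying in $\{h\geq t\}$ is a universal constant times $1/t$.

\begin{prop}\label{model}
There is a constant $C$ with the following property. For every $k\geq2$ there are $l\geq k$ and a ball complex $\cD$ on $N_l\cap\{h\leq2\cdot4^k\}$ such that:
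\begin{enumerate}
\item the cells of $\cD$ meeting $\{h>4^k\}$ are lifts under $\pi_k$ of cells of $\cE$;
\item $w(\cD)\leq(6+C4^{-k})\vol(N_l)/4\pi^2$.
\end{enumerate}
\end{prop}
\begin{proof}
In each cusp of $N_k$, the region between the spine and the level $h=4^k$ is a product $S\times[0,1]$, where $S$ is a torus bundle. Choose a fibre in each $S$ and a meridian disc in each wall. Let $T$ be a triangulation of $N_k\cap\{h\leq2\cdot4^k\}$ in which the following are subcomplexes: the strata of the spine, the meridian discs, the products of the chosen fibres with $[0,1]$, and the lifted cells of $\cE$.

Take $j>k$. In each cusp of $N_j$ the chosen fibre has $d_j$ lifts, and $d_j\to\infty$ as $j\to\infty$. Keep only two of them. They cut the cusp section into two copies of $T^2\times I$. In each copy choose two vertical annuli, over curves which meet once. Let $T'$ be a subdivision of the lift of $T$ to $N_j$ in which the products of these annuli with $[0,1]$ are subcomplexes.

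Now take $l>j$. Each copy of $T^2\times I$ in $N_l$ covers one in $N_j$ by multiplication by $2^{l-j}$ on the torus. So it contains $2^{l-j}$ parallel lifts of each annulus, and again we keep only two. The kept annuli and the lifts of the kept tori cut the cusp sections of $N_l$ into embedded cubes $Q$. Let $D$ be the union of the sets $\partial Q\times[0,1]$, and let $D'\subset D$ be the part coming from the annuli.

Start with the lift of $T'$ to $N_l$. Merge the lifted simplices of $T$ which contain a point lying in no simplex of $T$ that meets $D'$. The set $D$ is still a subcomplex.

The lifted meridian discs cut the walls of $N_l$ into balls, which we call \emph{blocks}. A block is \emph{dirty} if it meets $D$. Every wall winds around the base circle of an adjacent cusp, so it contains a dirty block. A \emph{run} is a maximal union of consecutive blocks which are not dirty, and it is therefore a ball. We now merge:
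\begin{itemize}
\item the balls $Q\times[0,1]$ and the runs;
\item each hexagon, edge or vertex of the spine such that all the hexagons containing it miss the dirty blocks;
\item the lifted cells of $\cE$ meeting $\{h>4^k\}$;
\item each lifted simplex of $\tau$ such that all the lifted simplices of $\tau$ containing it miss $D$.
\end{itemize}
A hexagon missing the dirty blocks lies in a single run of each incident wall. A run lies in a single $Q\times[0,1]$ on each side, and a simplex of $\tau$ missing $D$ lies in a single $Q\times[0,1]$. So Lemma~\ref{merge} applies, and gives a complex $\cD$ satisfying (1).

The vertices of $\cD$ are of three kinds. First, there are at most $6\chi(N_l)$ vertices of the spine all of whose incident cells have been merged, and these are simple. Second, there are lifted vertices of $\cE$ all of whose incident cells have been merged. They have universally bounded weight, and their number is at most a universal multiple of $4^{-k}\vol(N_l)$.

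Every other vertex lies within a distance of $D$ which is bounded independently of $j$ and $l$. Its weight is at most its number of flags in $T$, unless it is within bounded distance of $D'$, in which case we use $T'$. The total weight of these vertices is at most
$$
\big(C_k\,d_j^{-1}+C_{k,j}\,2^{j-l}\big)\vol(N_l)\ ,
$$
with constants depending only on the indicated parameters. We conclude by choosing first $j$ and then $l$ large.
\end{proof}

\section{Almost commuting permutations}\label{random}

Let $\Lambda<G$ be a lattice, and let $m$ be the invariant probability measure on $Y=G/\Lambda$. Fix $a_1,\dots,a_r\in G_1$ and $b_1,\dots,b_s\in G_2$. The aim of this section is the following finite approximation of their commuting actions on $Y$.

\begin{prop}\label{finite}
Let $\cU$ be a neighbourhood of $1$ in $G$, let $\delta>0$, and let finitely many bounded Borel functions on $Y$ be given. There are finite sets $U,V$, permutations $\beta_j$ of $V$, permutations $\alpha_{i,v}$ of $U$ for $v\in V$, and a map $\Phi\colon U\times V\to Y$ with the following properties. The average over $U\times V$ of each given function composed with $\Phi$ is within $\delta$ of its integral. Moreover, all but a fraction $\delta$ of the pairs $(u,v)$ satisfy, for all $i,j$:
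\begin{enumerate}
\item $\alpha_{i,\beta_jv}^{\pm1}(u)=\alpha_{i,v}^{\pm1}(u)$;
\item $\Phi(\alpha_{i,v}u,v)\in\cU a_i\Phi(u,v)$;
\item $\Phi(u,\beta_jv)\in\cU b_j\Phi(u,v)$.
\end{enumerate}
\end{prop}

We construct a random labelled graph modelling the $a_i$, whose law is almost invariant under each $b_j$. Random graphs with prescribed local statistics are a standard tool for actions of one free group~\cite{Bowen,Shriver}. The additional device here is that each edge carries information along a percolation cluster in the tree of the second group.

\subsection{Random squares}
Let $\cA$ be a finite Borel partition of $Y$ into sets of positive measure. We choose a point in each part and identify the part with this point. We view $(c,c',d,d')\in\cA^4$ as a square with horizontal sides $(c,c')$, $(d,d')$ and vertical sides $(c,d)$, $(c',d')$.

\begin{lemma}\label{squares}
Let $\theta>0$. There are a partition $\cA$ refining any given one, probability measures $p_i,q_j$ on $\cA^2$ with both marginals $m$, and measures $\nu_{ij}$ on $\cA^4$ of mass at least $1-2\theta$, such that
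$$
p_i\{c'\in\cU a_ic\}\geq1-\theta\,,\qquad q_j\{d\in\cU b_jc\}\geq1-\theta\,,
$$
\begin{equation}\label{corner}
\sum_{d'}\nu_{ij}(c,c',d,d')\leq(1-\theta)\,\frac{p_i(c,c')\,q_j(c,d)}{m(c)}\ ,
\end{equation}
and the analogue of~\eqref{corner} holds at each of the other three corners.
\end{lemma}
\begin{proof}
Choose a product $\cU_1\times\cU_2$ of small balls about $1$, with closure in the interior of $\cU$. Let $\zeta_1$ and $\xi_2$ be Haar-uniform in $\cU_1$ and $\cU_2$. Let $\xi_1,\xi_1'\in G_1$ and $\zeta_2,\zeta_2'\in G_2$ be Haar-uniform in much smaller balls of a common radius, and let $x\in Y$ have law $m$. All these variables are independent. Put $\zeta=(\zeta_1,\zeta_2)$, $\xi=(\xi_1,\xi_2)$, $a=a_i$, $b=b_j$, and consider the random square
$$
x,\qquad\zeta ax,\qquad\xi bx,\qquad(\xi_1'\zeta_1a,\ \zeta_2'\xi_2b)\,x\ .
$$
The last point equals both $\zeta'a(\xi bx)$ and $\xi'b(\zeta ax)$, where $\zeta'=(\zeta_1',\zeta_2')$, $\xi'=(\xi_1',\xi_2')$ and
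$$
\zeta_1'=\xi_1'\,\zeta_1\,a\xi_1^{-1}a^{-1}\,,\qquad\xi_2'=\zeta_2'\,\xi_2\,b\zeta_2^{-1}b^{-1}\ .
$$
As the smaller radius tends to zero, the laws of $(\zeta,\xi')$, $(\zeta',\xi)$ and $(\zeta',\xi')$ become arbitrarily close in total variation to that of $(\zeta,\xi)$. Each corner of the square has law $m$ and is independent of the group-valued variables.

Let $p_i,q_j$ be the laws of $(x,\zeta ax)$ and $(x,\xi bx)$, which have densities with respect to $m\times m$. We have shown that the joint law of any corner and its two neighbours is arbitrarily close to the measure whose density is the product of the corresponding densities $p_i$ and $q_j$.

Now choose $\cA$ fine, and replace all these measures by their images on powers of $\cA$. The conditional expectations $\bar p_i,\bar q_j$ of the densities are $L^1$-close to $p_i,q_j$. Since all marginals are $m$, we have
$$
\|p_iq_j-\bar p_i\bar q_j\|_{L^1(Y^3)}\leq\|p_i-\bar p_i\|_1+\|q_j-\bar q_j\|_1\ .
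$$
So we may assume that the three-point law at the first corner is within $\theta/4$ of $p_i(c,c')q_j(c,d)/m(c)$, and similarly at the other corners. Remove the excess mass from the law of the square, for one corner after another. This removes mass at most $\theta$. Multiplying by $1-\theta$ gives $\nu_{ij}$. The first two inequalities hold if all the parts outside a set of sufficiently small measure have sufficiently small diameter.
\end{proof}

We define $p_{-i}$, $q_{-j}$ and $\nu_{\pm i,\pm j}$ by reversing pairs and reflecting squares.

\subsection{Types}
Let $B$ be a finite subtree of the Cayley tree of the free group of rank $s$, and let $o\in B$ be a root. Oriented edges have labels in $\{\pm1,\dots,\pm s\}$. A \emph{type} consists of a map $x\colon B\to\cA$ on the vertices and, for each $i\in\{\pm1,\dots,\pm r\}$, a subtree $C_i\subset B$ with a map $x_i\colon C_i\to\cA$.

We choose a random type as follows. The map $x$ is the Markov chain on $B$ with law $q_j$ on the edges labelled $j$. Given $x$, the $2r$ pairs $(C_i,x_i)$ are independent, and each is grown from the root. We put $o\in C_i$, and $x_i(o)=c'$ with probability $p_i(x(o),c')/m(x(o))$. Let $y\to z$ be an edge labelled $j$ and directed away from $o$, with $y\in C_i$, $x(y)=c$, $x_i(y)=c'$ and $x(z)=d$. We put $z\in C_i$ and $x_i(z)=d'$ with probability
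\begin{equation}\label{step}
\frac{\nu_{ij}(c,c',d,d')\,m(c)}{p_i(c,c')\,q_j(c,d)}\ .
\end{equation}
With the remaining probability, which is at least $\theta$ by~\eqref{corner}, the tree $C_i$ does not cross this edge.

The $i$-th \emph{port} of a type is $(C_i,x|_{C_i},x_i)$. Its \emph{reverse} is obtained by exchanging the two maps. By~\eqref{step}, the $i$-th port is a killed Markov chain on $\cA^2$ with initial law $p_i$ and transition probabilities $\nu_{ij}/p_i$. Its reverse therefore has the law of the $(-i)$-th port.

The random graph $\GG_n(B,o)$ has vertices $1,\dots,n$, which carry independent random types. For every $i>0$ and every possible port $e$, consider the vertices whose $i$-th port is $e$ and the vertices whose $(-i)$-th port is the reverse of $e$. Choose, uniformly and independently, a matching of maximal size from the first set to the second. This defines partial injections $\alpha_1,\dots,\alpha_r$. By the law of large numbers, the expected number of unmatched ports is $o(n)$.

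Two such sequences of random graphs are \emph{$t$-close} if they can be coupled so that the expected number of vertices at which the types, or the values of some $\alpha_i^{\pm1}$, differ is at most $tn+o(n)$.

We will use the following observation twice. If one element is added to one side of a uniform matching of maximal size, the new uniform matching can be coupled to the old one so that at most two edges differ. Indeed, if that side was strictly smaller, match the new element to a uniformly chosen free element. Otherwise redirect a uniformly chosen edge to it with the appropriate probability. Changing $t$ elements therefore changes at most $2t$ edges.

\begin{lemma}\label{root}
If $o,o'\in B$ are adjacent, then $\GG_n(B,o)$ and $\GG_n(B,o')$ are $C\theta$-close, where $C$ depends only on $r$.
\end{lemma}
\begin{proof}
Let $j$ be the label of $o\to o'$. Consider a type in which every $C_i$ contains both $o$ and $o'$. Its probability is the product of
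$$
q_j(x(o),x(o'))\prod_i\frac{\nu_{ij}(x(o),x_i(o),x(o'),x_i(o'))}{q_j(x(o),x(o'))}
$$
and of factors associated to the other edges. This holds for both roots, with the same factors, because the other edges are directed in the same way. Such types have total probability at least $1-4r\theta$. Couple the types so that they agree with this probability, and apply the observation.
\end{proof}

Fix $L$ such that $(2r-1)(1-\theta)^L<1$.

\begin{lemma}\label{leaf}
Let $B'$ be obtained by attaching a leaf $z$ to a vertex $y\in B$ at distance at least $L$ from $o$. After forgetting all data at $z$, the graph $\GG_n(B',o)$ is $0$-close to $\GG_n(B,o)$.
\end{lemma}
\begin{proof}
Call types and ports on $B$ \emph{coarse}, and those on $B'$ \emph{fine}. Call a port \emph{long} if its tree contains $y$, and \emph{short} otherwise. A short fine port contains no data at $z$.

In either model consider the subgraph of edges joining long ports. As $n\to\infty$, the exploration of the component of a vertex converges to the following branching process. The first vertex has a random type. Across each long port we find a vertex whose type is conditioned to have the reverse port. We then continue through its other long ports.

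Given $x$ and one port, each other port is long with probability at most $(1-\theta)^L$. By the choice of $L$, the branching process is almost surely finite. Explorations from two vertices are asymptotically independent. Hence the fraction of vertices whose component is a given finite rooted tree with given types converges in probability to its probability under the branching process.

We claim that forgetting $z$ turns the fine branching process into the coarse one. By~\eqref{step}, the conditional law of a fine port given the whole coarse type depends only on the corresponding coarse port. Equivalently, the conditional law of the coarse type given a fine port is its conditional law given the coarse port. The claim follows by induction on the generations.

Thus, with probability tending to one, the two long subgraphs with their coarse types are isomorphic outside $o(n)$ vertices. Both laws are invariant under permutations of the vertices, so we can couple them to agree outside $o(n)$ vertices. Given these data, the short ports are matched uniformly by the same rule in both models. The observation completes the coupling.
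\end{proof}

\subsection{Proof of Proposition~\ref{finite}}
Take $\theta$ small in terms of $\delta,r,s$. Choose $\cA$ in Lemma~\ref{squares} so that the given functions oscillate by less than $\delta/2$ on each part. Let $B$ be the ball of radius $L$ about $o$.

The \emph{state} of $\GG_n(B,o)$ consists of the partial injections $\alpha_i$ and of the letter $x(o)$ of each vertex. Let $\mu$ be its law, a probability measure on a finite set. Each letter has law $m$. Apart from unmatched ports, the letters of $u$ and $\alpha_iu$ are the entries $x(o),x_i(o)$ of the type of $u$, whose joint law is $p_i$.

Let $o\to o'$ be the edge labelled $j>0$, and let $B'$ be the ball of radius $L$ about $o'$. By homogeneity of the tree, the state of $\GG_n(B',o')$ also has law $\mu$. Consider
$$
\GG_n(B,o),\qquad\GG_n(B\cup B',o),\qquad\GG_n(B\cup B',o'),\qquad\GG_n(B',o')\ .
$$
Repeated use of Lemma~\ref{leaf} couples the first two and the last two, and Lemma~\ref{root} couples the middle two. For $n$ large we obtain a coupling $\lambda_j$ of $\mu$ with itself such that the following holds for a uniformly chosen $u$, outside an event of probability $O_r(\theta)$. The values $\alpha_i^{\pm1}(u)$ are defined and agree in the two states, and the two letters of $u$ agree with a pair of law $q_j$.

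The tuples $(\mu,\lambda_1,\dots,\lambda_s)$ in which both marginals of every $\lambda_j$ equal $\mu$ form a rational polytope. After an arbitrarily small perturbation we may therefore assume that all probabilities are rational. Let $V$ be a finite set whose size is a common denominator, and assign states to its elements with frequencies $\mu$. There are permutations $\beta_j$ of $V$ such that the states of $(v,\beta_jv)$ have frequencies $\lambda_j$.

Put $U=\{1,\dots,n\}$. Let $\Phi(u,v)$ be the letter of $u$ in the state of $v$, and extend the partial injections of this state to permutations $\alpha_{i,v}$. The required properties follow from Lemma~\ref{squares}.\qed

\section{Reflecting families of surfaces}\label{reflection}

Let $R$ be a compact connected oriented surface of genus $\gamma\geq1$ with two boundary circles $\partial_0R$ and $\partial_1R$, and put $r=2\gamma+1$. We can write $R$ as the union of a disc $P$ and $r$ disjoint bands $A_i=[0,1]\times[0,1]$. Each band is attached to $P$ along $\{0,1\}\times[0,1]$, and its side $[0,1]\times\{e\}$ lies in $\partial_eR$ for $e=0,1$. To see this, identify the opposite sides of a $2r$-gon and remove discs around the two resulting vertices.

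We regard $P$ as a polygon with $2r$ \emph{attaching} sides and $2r$ \emph{free} sides. The free sides lie alternately in $\partial_0R$ and $\partial_1R$.

Let $U$ be a finite set, and let $S'$ be a closed oriented surface with a ball complex, possibly disconnected. For $i=1,\dots,r$ and $u,u'\in U$, let $B(i,u,u')\subset S'$ be a possibly empty subsurface which is a union of $2$-cells. We assume that
\begin{equation}\label{disjoint}
B(i,u,u')\cap B(i,u_1,u_1')=\emptyset\quad\text{if exactly one of }u=u_1,\ u'=u_1'\text{ holds}.
\end{equation}
We form the compact $4$-manifold
\begin{equation}\label{Z}
Z=(P\times U\times S')\ \cup\ \bigsqcup_{i,u,u'}A_i\times B(i,u,u')\ ,
\end{equation}
where the two ends of $A_i$ are attached to $P\times\{u\}$ and $P\times\{u'\}$ respectively, with the identity in the second factor.

There is a natural map $Z\to R$, and we let $\partial_eZ$ be the preimage of $\partial_eR$. The closure of the rest of $\partial Z$ is the \emph{vertical boundary}. It is a product $\Xi\times[0,1]$, where $[0,1]$ is the second coordinate of the bands and of the attaching sides. The surface $\Xi$ inherits a ball complex from $S'$ and from the first coordinate of the bands. A ball complex on $Z$ is \emph{adapted} if every cell of the product complex $\Xi\times[0,1]$ is a union of its cells.

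\begin{prop}\label{reflect}
Let $\cC$ be an adapted ball complex on $Z$. For every odd $K\geq1$ there are a closed connected oriented surface $S_K$ and a ball complex $\cC_K$ on $S_K\times S'$ such that, as $K\to\infty$,
$$
\chi(S_K)=K|U|\chi(R)+O(1)\,,\qquad w(\cC_K)\leq K\big(w(\cC)+4w_\partial(\cC)\big)+O(1)\ .
$$
\end{prop}
\begin{proof}
We first embed $Z$ in a product, with no concern for efficiency. To each attaching side of $P\times U$ glue a polygon having $|U|$ further disjoint marked sides. For each $(i,u,u')$, join by a strip a marked side of the polygon at the initial $i$-th side of $P\times\{u\}$ to a marked side of the polygon at the final $i$-th side of $P\times\{u'\}$. Use each marked side once and respect orientations. Capping the boundary with discs gives a closed connected surface $S_1$.

For each $(i,u,u')$ embed a copy of $A_i$ in $S_1$, running through the two polygons and the strip. Two of these bands can meet only if they share exactly one end. By~\eqref{disjoint} we obtain an embedding $Z\subset S_1\times S'$ which is the inclusion on $P\times U\times S'$. Let $W$ be the closure of its complement.

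Now take $K$ copies of $Z$. Glue the $k$-th to the $(k+1)$-st by the identity of $\partial_1Z$ if $k$ is odd, and of $\partial_0Z$ if $k$ is even. The result is
$$
Z_K=(P_K\times U\times S')\ \cup\ \bigsqcup_{i,u,u'}[0,1]\times[0,K]\times B(i,u,u')\ ,
$$
where $P_K$ consists of $K$ copies of $P$, consecutive copies being glued along $r$ free sides. The surface $P_K$ is connected and orientable, with $\chi(P_K)=K-r(K-1)$. Since $K$ is odd, its boundary is obtained from $\partial P$ by stretching each attaching side from $[0,1]$ to $[0,K]$. In particular it is a single circle.

Let $S_K$ be obtained from $S_1$ by replacing each disc $P\times\{u\}$ by a copy of $P_K$. Then $\chi(S_K)=\chi(S_1)+(K-1)|U|\chi(R)$. Rescaling $[0,K]$ to $[0,1]$ in the bands embeds $Z_K$ in $S_K\times S'$. The closure of the complement is the same manifold $W$ for every $K$.

Give $Z_K$ the $K$ mirror copies of $\cC$. Its boundary complex subdivides the complex $\cB$ made of the cells of $\cC$ in the two free ends and of the cells $\xi\times[0,K]$, for $\xi$ a cell of $\Xi$. As a complex on $\partial W$, it does not depend on $K$. On a collar of $\partial W$ use the product cells $b\times I$ for $b\in\cB$. On the rest of $W$ use a fixed triangulation whose boundary subdivides $\cB$. This defines $\cC_K$, and its vertices outside $Z_K$ have total weight independent of $K$.

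Consider a flag at a vertex of $\partial Z_K$ which enters the collar. It consists of cells $c_0,\dots,c_j$ of $\partial Z_K$ followed by $b_j\times I,\dots,b_3\times I$, for some $0\leq j\leq3$. For fixed $j$ it is encoded by a flag of $Z_K$ at the same vertex, as in the proof of Lemma~\ref{merge}. So the collar multiplies the number of flags at this vertex by at most five, which gives the estimate.
\end{proof}

\section{Efficient triangulations of products}\label{products}

Both of our theorems will follow from the next statement.

\begin{prop}\label{one}
For every $\varepsilon>0$ there are closed connected oriented surfaces $S,S'$ of genus at least two and a ball complex on $S\times S'$ of weight at most $(6+\varepsilon)\chi(S\times S')$.
\end{prop}

The proof occupies Subsections~\ref{charts}--\ref{count}. We will map most of a manifold $Z$ of the form~\eqref{Z} to some $N_l$ by a local homeomorphism, and pull back the complex of Proposition~\ref{model}. The order in which the parameters are chosen matters, and is recorded in Subsection~\ref{choices}.

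\subsection{Averaging local isometries}\label{charts}
Fix a closed oriented hyperbolic surface $\Sigma=\Gamma\backslash\Hy^2$, with a ball complex of geodesic polygons having three edges at each vertex. In a trivalent complex every union of $2$-cells is a subsurface. A \emph{tile} is a product of two $2$-cells, in $\Sigma\times\Sigma$ or in a covering. Fix a $\Gamma\times\Gamma$-equivariant Lipschitz semialgebraic partition of unity $\{\omega_t\}$ on $X$, indexed by the tiles, such that $\omega_t$ vanishes on the tiles which do not meet $t$.

Let $N$ be $E$ or some $N_l$. A \emph{chart} is a map $\psi\colon X\to N$ given by an element of $G$ followed by the projection. Its \emph{height at a tile} $t$ is the maximal height on $\psi(t)$. Two charts are \emph{$\eta$-close at $t$} if they differ by precomposition with an element of $G$ moving the points of $t$ by at most $\eta$. The logarithm of the height is uniformly Lipschitz. So we can fix $H\geq2^{10}$ such that, under any chart, the height varies by a factor less than $H^{1/10}$ on each tile.

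The injectivity radius of $N_l$ on $\{h\leq H4^k\}$ is bounded below independently of $l\geq k\geq2$. On $\{h\leq H\}$ this holds because $N_l$ covers $N_2$. On the rest it follows by using $\pi_k$, because the injectivity radius of $E$ does not decrease when $y,y'$ are scaled down.

Suppose that charts $\psi_t$ are assigned to the tiles meeting a tile $t_0$, and that they are $O(\eta)$-close at $t_0$ to a chart $\psi$ with height in this range. Write $\psi_t=\psi\circ\zeta_t$ with $\zeta_t$ near the identity, and define on $t_0$
\begin{equation}\label{average}
f(p)=\psi\Big(\sum_t\omega_t(p)\,\zeta_t(p)\Big)\ .
\end{equation}
The sum is taken in the hyperboloid model of each factor and then normalized. For $\eta$ small, the injectivity radius bound shows that $f$ depends only on the $\psi_t$. So the maps on adjacent tiles agree.

The map $f$ is semialgebraic. Locally it is the composition of $\psi$ with a perturbation of the identity of size $O(\eta)$ in the Lipschitz norm. Hence, in the interior of its domain, it is a local homeomorphism which is locally $(1+O(\eta))$-bi-Lipschitz. The same construction applies to charts into $E$ of height at most $2H$, and it commutes with $\pi_k$. From now on, the constants in $O(\eta)$ and $O(\varepsilon)$ depend only on $\cE$ and on the data fixed in this subsection.

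\subsection{The choice of parameters}\label{choices}
Fix a small $\varepsilon>0$. In each step below, ``large'' and ``small'' refer to everything chosen before.

\emph{Step 1.} Take $\eta\leq\varepsilon$ small enough for Subsection~\ref{charts}. For each tile, equivariantly, choose a finite $\eta$-dense set among the charts into $E$ with height in $[H^{-1},H]$. Formula~\eqref{average} applied to these charts produces finitely many maps from tiles of $\Sigma\times\Sigma$ to $E$. Let $T_0$ be a triangulation of $\Sigma\times\Sigma$ in which the tiles, and the preimages of the cells of $\cE$ under all these maps, are subcomplexes.

\emph{Step 2.} Take $k$ large, and let $N=N_l$ and $\cD$ be given by Proposition~\ref{model}. We \emph{round} each chart into $N$ of height at most $H4^k$ to an $\eta$-close one, as follows. If its height is at least $H^{-1}4^k$, we use a lift under $\pi_k$ of a chart from Step~1. Otherwise we use a fixed finite $\eta$-dense set. Rounded charts again produce finitely many maps from tiles to $N$. Let $T_1$ be a subdivision of $T_0$ in which the preimages of the cells of $\cD$ under these maps are subcomplexes. Let $\rho$ exceed ten times the intrinsic diameters of the tiles and of the cells of $\cD$.

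\emph{Step 3.} Let $R$ be obtained from a connected covering of $\Sigma$ of large degree by removing the interiors of two disjoint $2$-cells. Decompose it into a disc and bands as in Section~\ref{reflection}. Let $T_2$ be a triangulation of $R\times\Sigma$ which subdivides both the lift of $T_1$ and the product of this decomposition with the complex on $\Sigma$.

\emph{Step 4.} Let $R'$ be obtained from a connected covering of $\Sigma$ of large degree by removing the interior of one $2$-cell. Cut $R$ along the arcs $\{1/2\}\times[0,1]$ of the bands to get a polygon $F$. Cut $R'$ along disjoint proper arcs to get a polygon $F'$. Lift both to $\Hy^2$. Let $a_i\in G_1$ and $b_j\in G_2$ be the side pairings, normalized so that crossing the $i$-th or $j$-th arc positively leads to $a_i^{-1}F$ or $b_j^{-1}F'$.

\emph{Step 5.} Apply Proposition~\ref{finite} to $Y=G/\Lambda_l$, with $\cU$ and $\delta$ small. A point $y=g\Lambda_l$ defines the chart $\psi_y(p)=\Lambda_lg^{-1}p$. As test functions we take
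\begin{equation}\label{test}
y\longmapsto\frac{\vol\{p\in F\times F':\psi_y(p)\in\Omega\}}{\vol(R\times R')}
\end{equation}
for finitely many sets $\Omega\subset N$, which are specified in Subsection~\ref{count} and depend only on Steps 1 and~2. The integral of~\eqref{test} is $\vol(\Omega)/\vol(N)$.

\subsection{The construction}
Glue copies of $F'$ indexed by $V$ according to the permutations $\beta_j$. This gives a covering $R'_V\to R'$. Cap its boundary circles with $2$-cells to obtain a closed surface $S'$ with a trivalent ball complex.

Let $B(i,u,u')$ be the union of those $2$-cells of $R'_V$ which meet only polygons $v$ with $\alpha_{i,v}(u)=u'$. Each $\alpha_{i,v}$ is a bijection, so~\eqref{disjoint} holds. Let $Z$ be the manifold~\eqref{Z}, and let $Z_0\subset Z$ be the part over $R'_V$.

The natural map $Z_0\to R\times R'$ is locally injective and at most $|U||V|$-to-one. It is a local homeomorphism away from the vertical boundary. We pull back the path metric and the triangulation $T_2$. The manifold $Z_0$ is divided into \emph{pieces} indexed by $U\times V$, each a subset of a copy of $F\times F'$. We give the piece $(u,v)$ the chart $\psi_{\Phi(u,v)}$. A piece is \emph{bad} if it violates one of conditions (1)--(3) of Proposition~\ref{finite}.

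Let $\Delta\subset Z_0$ be the union of the bad pieces, the vertical boundary and the preimage of $R\times\partial R'$. Let $\Delta'$ be the preimage of $\partial R\times R'$. By condition (1), every point of the vertical boundary in $Z_0$ either lies over $\partial R'$ or is at bounded distance from a bad piece, with a bound depending only on $R$, $R'$ and their decompositions.

By conditions (2) and (3), the charts of adjacent pieces which are not bad agree up to an element of $\cU$, after the side pairing. We can therefore choose $\cU$ so that, on every developed ball of radius $\rho/2$ missing $\Delta\cup\Delta'$, the charts of all the pieces are $\eta$-close.

Give each tile at distance more than $\rho$ from $\Delta\cup\Delta'$ the chart of a piece which meets it, and round this chart if its height is at most $H4^k$. Formula~\eqref{average} defines a map $f$ to $N$ on the tiles which are at distance more than $2\rho$ from $\Delta\cup\Delta'$ and have height at most $H^{1/2}4^k$. Let $Z_1$ be the set where $f$ is defined and $h\circ f\leq2\cdot4^k$.

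At distance more than $3\rho$ from $\Delta\cup\Delta'$, the map $f$ is defined near $Z_1$, and the cells of $\cD$ lift through it by path lifting. In this region we have a coarse decomposition consisting of:
\begin{itemize}
\item the lifts of the cells of $\cD$ which are not contained in its boundary;
\item the simplices of $T_0$ which miss the interior of $Z_1$.
\end{itemize}
All of these are unions of simplices of $T_1$. The two families fit together along $\partial Z_1$. Indeed, near the preimage of $\{4^k\leq h\leq2\cdot4^k\}$ all the charts come from Step~1. By Proposition~\ref{model}(1), the lifted cells which meet $\partial Z_1$ are therefore unions of simplices of $T_0$.

We now apply Lemma~\ref{merge} twice, starting from $T_2$. First we merge the simplices of $T_1$ containing a point at distance more than $\rho$ from $\Delta$. Then we merge the coarse cells containing a point at distance more than $5\rho$ from $\Delta\cup\Delta'$.

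Finally we extend the complex to $Z$ by the products of the cells of $P\times U$ with the caps. This adds no vertex. It multiplies the number of flags at a vertex over $\partial R'$ by at most four, by the argument used for the collar in Proposition~\ref{reflect}. The resulting complex $\cC$ is adapted, since nothing was merged on the vertical boundary.

\subsection{Counting the vertices}\label{count}
Put
$$
\mathcal V=|U||V|\,\vol(R\times R')/4\pi^2\ .
$$
We divide the vertices of $\cC$ into five classes. The first two consist of those at distance more than $6\rho$ from $\Delta\cup\Delta'$.

\emph{Lifts of interior vertices of $\cD$.} Such a lift has the same weight as its image $q$. Let $r_0$ be a fixed radius, small compared with the tiles and with the injectivity radius bound of Subsection~\ref{charts}. The lifts of the ball of radius $r_0$ about $q$ are disjoint, and each has volume at least $1-O(\eta)$ times that of the ball. The charts of the pieces map them into the ball $\Omega$ of radius $r_0+O(\eta)$ about $q$. By~\eqref{test}, for $\delta$ small the number of lifts of $q$ is at most
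$$
(1+O(\eta))\,4\pi^2\mathcal V/\vol(N)\ .
$$
By Proposition~\ref{model}(2), this class has total weight at most $(6+O(\varepsilon))\mathcal V$ if $k$ is large.

\emph{Vertices of $T_0$ outside the interior of $Z_1$.} All the cells containing such a vertex are unions of simplices of $T_0$, so its weight is at most its number of flags in $T_0$. The charts of the pieces map the tiles containing it into $\Omega=\{h\geq H^{-1}4^k\}$, which has relative volume $O(4^{-k})$ in $N$. By~\eqref{test}, the total weight is at most $C(T_0)4^{-k}\mathcal V$. This is at most $\varepsilon\mathcal V$, since $k$ was chosen after $T_0$.

\emph{Vertices within $6\rho$ of $\Delta'$ but not of $\Delta$.} Their weights are bounded by their numbers of flags in $T_1$. The surface $R$ has only two boundary circles, of bounded length. So the total weight is at most $C(T_1,\rho)\mathcal V/\area(R)$, which is at most $\varepsilon\mathcal V$ by Step~3.

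\emph{Vertices within $6\rho$ of the preimage of $R\times\partial R'$.} In the same way, their total weight is at most $C(R,T_2,\rho)\mathcal V/\area(R')$, which is at most $\varepsilon\mathcal V$ by Step~4.

\emph{The remaining vertices.} These lie at bounded distance from one of the at most $\delta|U||V|$ bad pieces. The lift of $T_2$ has bounded valence and finitely many isometry types of simplices, so a ball of given radius meets a bounded number of simplices. The total weight is at most $C\delta\mathcal V$, where $C$ depends only on Steps 1--4. This is at most $\varepsilon\mathcal V$ by Step~5.

All the boundary vertices belong to the last three classes. Hence
$$
w(\cC)+4w_\partial(\cC)\leq(6+O(\varepsilon))\,\mathcal V\ .
$$
We have $|\chi(R)|\geq\area(R)/2\pi$. The surface $S'$ is a branched covering of degree $|V|$ of the closed hyperbolic surface containing $R'$. So each of its components has genus at least two, and $|\chi(S')|\geq|V|\area(R')/2\pi$. Proposition~\ref{reflect} now gives
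$$
\limsup_{K\to\infty}\frac{w(\cC_K)}{\chi(S_K\times S')}\leq6+O(\varepsilon)\ .
$$
Take $K$ large and pass to a component of $S'$ for which the ratio is smallest. Since $\varepsilon$ was arbitrary, this proves Proposition~\ref{one}.\qed

\subsection{Proof of Theorem~\ref{main}}
It remains to pass from one efficient product to all products of large genus.

\begin{varthm}[Theorem~\ref{main}]
Both $\sigma(\Sigma_g\times\Sigma_h)/gh$ and $\|\Sigma_g\times\Sigma_h\|^\Z/gh$ tend to $24$ as $g,h\to\infty$.
\end{varthm}
\begin{proof}
Both invariants are at least the simplicial volume~\cite{FFM}, so the lower bound follows from Theorem~\ref{bucher}.

Fix $\varepsilon>0$, and let $\cC$ be a complex on $S\times S'$ given by Proposition~\ref{one}. Triangulate $S$ and $S'$, and let $T$ be a triangulation subdividing both $\cC$ and the product complex. Put
$$
d=\lfloor\chi(\Sigma_g)/\chi(S)\rfloor\,,\qquad d'=\lfloor\chi(\Sigma_h)/\chi(S')\rfloor\ .
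$$
The surface $\Sigma_g$ is obtained from a connected covering of $S$ of degree $d$ by replacing one triangle by a triangulated surface from a fixed finite list. The same holds for $\Sigma_h$, with $S'$ and $d'$.

Take the product complex on $\Sigma_g\times\Sigma_h$, and subdivide the product of the unmodified parts by the lift of $T$. Then merge the lifted cells of $\cC$ which contain a point farther than a suitable constant from the modified part. The resulting complex has weight at most
$$
dd'\,w(\cC)+C(d+d')\leq4(6+\varepsilon)gh+C(g+h)\ ,
$$
with $C$ independent of $g$ and $h$. Lemma~\ref{dual} gives the upper bound.
\end{proof}

\subsection{Proof of Theorem~\ref{stable}}
The manifold $M$ is covered by products $\Sigma_g\times\Sigma_h$ with $g$ and $h$ both arbitrarily large. The degree of such a covering is $4(g-1)(h-1)/\chi(M)$. By Theorem~\ref{main}, both $\sigma_\infty(M)$ and $\|M\|^\Z_\infty$ are at most $6\chi(M)$. They are at least $\|M\|$, which equals $6\chi(M)$ by Theorem~\ref{bucher} and multiplicativity.\qed

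\end{document}
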